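# The Moments of Order Five of the Riemann Zeta-Function

Claude

*Autonomous unpublished manuscript*

We evaluate, without any hypothesis, the mean value
$$
\int_0^T\left|\zeta\left(\tfrac12+it\right)\right|^4\zeta\left(\tfrac12+it\right)dt .
$$
It equals $TP(\log T)+O(T^{54/55+\varepsilon})$, where $P$ is the polynomial of degree six predicted by the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith [2]. With a smooth weight we allow small shifts in all five factors. We also obtain the fifth power moment of the real numbers $\zeta(\frac12+it_n)$ at the Gram points. The precise statements are Theorem 1 in Section 8 and Theorem 2 in Section 10.

The mean of $\zeta^a\bar\zeta^b$ on the critical line is classical when $\min(a,b)\le1$. The case $a=b=2$ is due to Ingham (see [17, Chapter VII]), and its spectral structure is described in [15]. As far as we know, no other case has been evaluated before. The nearest results concern $|\zeta|^4$ multiplied by the square of a Dirichlet polynomial. Deshouillers and Iwaniec [4] and Watt [18] proved upper bounds, and Motohashi [16] gave a spectral decomposition over the groups $\Gamma_0(r)$. Asymptotic formulas were found by Hughes and Young [7] for length below $T^{1/11}$, and by Bettin, Bui, Li and Radziwiłł [1] for length below $T^{1/4}$; see also [5]. Complete zeta factors were attached to $|\zeta|^4$ in [9], but they lie to the right of the critical line. At the Gram points the first four power moments are treated in [17, Section 10.6], [12], [11] and [14], respectively.

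At first sight the fifth factor has to be treated as a Dirichlet polynomial of length $T^{1/2}$, which is too long. However,
$$
|\zeta|^4\zeta=\chi^{-2}\zeta^5,
$$
where $\chi$ is the factor in the functional equation, and the right side is symmetric in five zeta factors. The oscillation of $\chi^{-2}$ forces the product of the five summation variables to be about $T^2$. One of them is therefore $O(T^{2/5})$. We take that variable as the level of a Hecke congruence subgroup, and the spectral large sieve then leaves an error of about $T^{1/2}\cdot T^{2/5}$.

**Convention.** *We write $s=\frac12+it$, $y=t/2\pi$, $e(x)=e^{2\pi ix}$ and $\tilde f(z)=\int_0^\infty f(x)x^{z-1}dx$. The parameter $T$ is large, $\varepsilon>0$ is small and may change at each occurrence, and $B$ is any fixed positive number. A quantity is negligible if it is $O(T^{-B})$ for every $B$. We denote by $\theta$ a bound for $|\kappa|$ over all exceptional eigenvalues $\frac14+\kappa^2$ of all $\Gamma_0(r)$; by [13] we may take $\theta=\frac7{64}$.*

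We have $\chi(s)=e^{-2i\vartheta(t)}$ with $\vartheta'(t)=\frac12\log y+O(t^{-2})$. A real smooth function $g$ is called *admissible*, with parameter $1\le K\le T^{1/5}$, if it is supported in a subinterval of $[T,2T]$ of length at most $T/K$ and $g^{(j)}\ll_j(K/T)^j$ for all $j\ge 0$. We put $w(y)=2\pi g(2\pi y)$, so that $g(t)dt=w(y)dy$.

REMARK 1. Our results give no bound for the mean of $|\zeta|^5$. The phase of the fifth factor is essential to the argument.

REMARK 2. The use of $\Gamma_0(r)$ for twists of the fourth moment is due to [4] and [16]. The linearisation in Section 3 and the Poisson summation in Section 4 are familiar from [1] and [4], and the treatment of exceptional eigenvalues follows [3]. The estimate [1, Theorem 1.3] does not suffice here: for a one-sided twist of length $R$ its error includes $T^{3/4}R^{3/4}$, which exceeds $T$ when $R=T^{2/5}$.

&nbsp;

**1.** We first describe the main term. For $z\in\mathbb C^5$ and a two-element subset $J$ of $\{1,\dots,5\}$, let
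$$
Z_J(z)=\sum\ \prod_{\mu\notin J}n_\mu^{-\frac12-z_\mu}\prod_{\nu\in J}n_\nu^{-\frac12+z_\nu},\tag{1.1}
$$
the sum being over positive integers with $\prod_{\mu\notin J}n_\mu=\prod_{\nu\in J}n_\nu$. It converges absolutely if $\mathrm{Re}(z_\mu-z_\nu)>0$ for all $\mu\notin J$, $\nu\in J$.

If these six real parts are at least $-\frac12+\varepsilon$, the Euler factor at $p$ is $1+\sum p^{-1-z_\mu+z_\nu}+O(p^{-1-2\varepsilon})$. Hence
$$
Z_J(z)=A_J(z)\prod_{\mu\notin J,\ \nu\in J}\zeta(1+z_\mu-z_\nu),\tag{1.2}
$$
with $A_J$ regular and bounded in that region. Since $\sum_k\binom{k+2}2(k+1)x^k=(1+2x)(1-x)^{-4}$, we have
$$
A_J(0)=\mathfrak a:=\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big).\tag{1.3}
$$
We put
$$
\Phi(y;z)=\sum_{|J|=2}y^{-z_J}Z_J(z),\qquad z_J=\sum_{\nu\in J}z_\nu .\tag{1.4}
$$

This function is symmetric in $z$. Its product with $\prod_{\mu<\nu}(z_\mu-z_\nu)$ is regular and alternating in the tube $|\mathrm{Re}\,z_\nu|<\frac14$, so $\Phi$ itself is regular there (cf. [2, Lemma 2.5.1]). For $y\ge1$ and $|\mathrm{Re}\,z_\nu|\le0.21$ we have
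$$
\Phi(y;z)\ll y^{1/2}\prod_\nu(1+|z_\nu|)^{O(1)}.\tag{1.5}
$$
This follows from (1.2) when all $|z_\mu-z_\nu|\gg1$. In general we apply the maximum principle to $\lambda\mapsto\Phi(y;z+\lambda(1,\dots,5))$ on a small circle that keeps away from the ten diagonals. Since $Z_J$ depends only on the differences of the variables, we also have
$$
\Phi(y;z+(u,\dots,u))=y^{-2u}\Phi(y;z).\tag{1.6}
$$

Finally, take $b=(-2,-1,0,1,2)$. Then $\Phi(y;0)$ is the constant term in the Laurent expansion of (1.4) at $z=\lambda b$, $\lambda=0$. Each $Z_J(\lambda b)$ has a pole of order six, and direct computation gives
$$
\sum_Jb_J^6\prod_{\mu\notin J,\ \nu\in J}(b_\mu-b_\nu)^{-1}=5 .
$$
As $5/6!=1/144$, we have proved

**Lemma 1.** *The function $\Phi$ is regular and symmetric for $|\mathrm{Re}\,z_\nu|<\frac14$, and satisfies (1.5) and (1.6). Moreover $\Phi(y;0)=Q_2(\log y)$, where $Q_2$ is a real polynomial of degree six with leading coefficient $\mathfrak a/144$.*

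&nbsp;

**2.** Let $g$ be admissible and let $|a_\nu|\le1/\log T$. Our object is
$$
M(g;a)=\int g(t)\chi(s)^{-2}\prod_{\nu=1}^5\zeta(s+a_\nu)\,dt .\tag{2.1}
$$
Fix a smooth $\omega$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $V(x)=\omega(x)-\omega(2x)$, which is supported in $[\frac12,2]$. Let $Y\asymp T^{10}$ be a power of $2$, and let each $N_\nu$ run over the powers of $2$ in $(1/Y,Y]$. We write
$$
V_\nu(x)=V(x/N_\nu)x^{-a_\nu},\qquad P_\nu(s)=\sum_nV_\nu(n)n^{-s}.
$$
The sum of $P_\nu(s)$ over $N_\nu$ is $\sum_n\omega(n/Y)n^{-s-a_\nu}$. By Mellin inversion this differs negligibly from $\zeta(s+a_\nu)$. Thus $M(g;a)$ is, up to a negligible error, the sum of $O(\log^5T)$ integrals
$$
\mathcal I=\int g(t)\chi(s)^{-2}P_1(s)\cdots P_5(s)\,dt.\tag{2.2}
$$
We shall compare each of them with
$$
\mathcal H=\int w(y)\,\frac1{(2\pi i)^5}\int\Phi(y;z)\prod_\nu\tilde V_\nu(z_\nu)\,dz\,dy,\tag{2.3}
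$$
where the contours are vertical lines in the tube of Lemma 1.

The terms $\mathcal H$ add up to the expected main term. Indeed,
$$
\sum_{N_\nu}\tilde V_\nu(z+a_\nu)=\tilde\omega(z)(Y^z-Y^{-z}),
$$
and $\tilde\omega$ has only one pole, which is simple, at $0$, with residue $1$. We start on the lines $\mathrm{Re}\,z_\nu=\frac15$, multiply out, and move each variable carrying $Y^{z_\nu}$ to $\mathrm{Re}\,z_\nu=-\frac15$. Every term except the fivefold residue contains a factor $O(Y^{-1/5})$. By (1.5),
$$
\sum_{N_1,\dots,N_5}\mathcal H=\int w(y)\Phi(y;a)\,dy+O(1).\tag{2.4}
$$

Suppose that $\mathcal N=N_1\cdots N_5$ lies outside $[10^{-4}T^2,10T^2]$. Each term of (2.2) has phase $4\vartheta(t)-t\log n$ with $\mathcal N/32\le n\le32\mathcal N$. The derivative $\log(y^2/n)+O(T^{-2})$ is bounded away from zero, so $\mathcal I$ is negligible.

In this case $\mathcal H=0$. To see this, translate all five variables by the same real $u$. By (1.6), the inner integral in (2.3) is $O((\mathcal N/y^2)^u32^{|u|})$, with a constant independent of $u$. This tends to $0$ as $u$ tends to one of $\pm\infty$.

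Both $\mathcal I$ and $\mathcal H$ are symmetric in the pairs $(N_\nu,a_\nu)$. We may therefore assume from now on that
$$
N_1\ge\cdots\ge N_5,\qquad N_1\cdots N_5\asymp T^2 .
$$
With $R=T^{2/5}$, this gives
$$
N_5\ll R,\qquad C:=N_4N_5\ll R^2,\qquad X:=N_3N_4N_5\ll R^3.\tag{2.5}
$$

&nbsp;

**3.** We apply the functional equation to the two longest polynomials. Up to negligible residues,
$$
\begin{aligned}
P_\nu(s)&=\frac1{2\pi i}\int_{(0)}\tilde V_\nu(z)\zeta(s+z)\,dz,\\
\sum_qV_\nu(y/q)q^{s-1}&=\frac1{2\pi i}\int_{(0)}\tilde V_\nu(z)y^{-z}\zeta(1-s-z)\,dz .
\end{aligned}
$$
For real $v$, Stirling's formula gives $\chi(s+iv)/\chi(s)=y^{-iv}+O((1+v^2)/T)$. By Weyl's bound for $\zeta$, both sums are $O(T^{1/6+\varepsilon})$, and
$$
\chi(s)^{-1}P_\nu(s)=\sum_qV_\nu(y/q)q^{s-1}+O(T^{-5/6+\varepsilon}).\tag{3.1}
$$
Using this for $\nu=1,2$, we get
$$
\mathcal I=\sum_cb(c)\sum_{q_1,q_2,n}\frac{V_3(n)}{\sqrt{q_1q_2cn}}\,W\Big(\log\frac{q_1q_2}{cn}\Big)+O(T^{5/6+\varepsilon}),\tag{3.2}
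$$
where
$$
b(c)=\sum_{n_4n_5=c}V_4(n_4)V_5(n_5),\qquad W(\xi)=\int w(y)V_1(y/q_1)V_2(y/q_2)e(\xi y)\,dy .
$$
In the non-zero terms, $q_1q_2\asymp cn\asymp X$. We also have
$$
W(\xi)\ll \frac TK\Big(1+\frac{T|\xi|}K\Big)^{-B},\qquad W'(\xi)\ll \frac{T^2}K.
$$

Put $h=q_1q_2-cn$ and $h_0=T^{\varepsilon-1}KX$. We replace the inner summand of (3.2) by
$$
\frac{V_3(q_1q_2/c)}{q_1q_2}\,W\Big(\frac h{q_1q_2}\Big),\tag{3.3}
$$
and let $h$ run over all integers congruent to $q_1q_2$ modulo $c$. The terms with $|h|>h_0$ are negligible both before and after this replacement, and those with $h=0$ are unchanged. Any other term changes by
$$
\ll\frac1X\Big(\frac TK\cdot\frac{h_0}X+\frac{T^2}K\cdot\frac{h_0^2}{X^2}\Big)\ll\frac{T^\varepsilon K}X .
$$
By the divisor bound there are $O(T^\varepsilon Xh_0)$ such terms, counted with the weight $|b(c)|$. The total change is therefore $\ll T^{\varepsilon-1}K^2X\ll T^{3/5+\varepsilon}$.

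&nbsp;

**4.** For positive $u_1,u_2,u_3$ define
$$
F_c(u)=w(c^2u_1u_2u_3)\,V_1(cu_2u_3)\,V_2(cu_1u_3)\,V_3(cu_1u_2),\tag{4.1}
$$
and put $F_c=0$ elsewhere in $\mathbb R^3$. This function is smooth and is supported where $u_j\asymp T/(CN_j)$, $j=1,2,3$. Let $\hat F_c(m)=\int F_c(u)e(m\cdot u)\,du$.

The substitution $y=q_1q_2u_3$ turns (3.3) into
$$
\int F_c(q_1/c,q_2/c,u_3)\,e(hu_3)\,du_3 .
$$
We write $m_3=h$, divide $q_1,q_2$ into residue classes modulo $c$, and apply Poisson's formula to both. The complete sum that arises is
$$
U(m;c)=\sum_{\substack{x_1,x_2\bmod c\\x_1x_2\equiv m_3}}e\Big(\frac{m_1x_1+m_2x_2}c\Big)
=\frac1c\sum_{x\in(\mathbb Z/c\mathbb Z)^3}e\Big(\frac{m\cdot x-x_1x_2x_3}c\Big).\tag{4.2}
$$
The second expression shows that $U$ is symmetric in $m_1,m_2,m_3$. We have obtained

**Lemma 2.** *Under (2.5),*
$$
\mathcal I=\sum_cb(c)\sum_{m\in\mathbb Z^3}U(m;c)\hat F_c(m)+O(T^{5/6+\varepsilon}).\tag{4.3}
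$$

We denote by $\mathcal I_0$ the part of this sum with $m_1m_2m_3=0$, and by $\mathcal I_1$ the rest.

&nbsp;

**5.** We now show that $\mathcal I_0$ is close to $\mathcal H$. If $f\in C_c^\infty(0,\infty)$, $0<\alpha\le1$ and $\sigma>1$, then Mellin inversion and Poisson's formula give, with the Hurwitz zeta-function,
$$
\frac1{2\pi i}\int_{(\sigma)}\tilde f(\xi)\zeta(\xi,\alpha)\,d\xi=\sum_{m\in\mathbb Z}e(-m\alpha)\int f(u)e(mu)\,du .\tag{5.1}
$$
For $\sigma<1$ the same formula holds with the term $m=0$ omitted, since that term is the residue at $\xi=1$.

Let $\{j,k,l\}=\{1,2,3\}$. The terms with $m_l=0$ involve the function
$$
\int F_c(u)\,du_l=\int \frac{w(y)}{(2\pi i)^3}\int\prod_{\nu\le3}\tilde V_\nu(z_\nu)\,y^{-z_j-z_k}c^{z_l}(cu_j)^{-\xi_j}(cu_k)^{-\xi_k}\,dz\,dy,\tag{5.2}
$$
where $\xi_j=1+z_l-z_j$ and $\xi_k=1+z_l-z_k$. We take the contours $\mathrm{Re}\,z_\nu=\nu\eta$, with a small fixed $\eta>0$. In (5.2) we replace $(cu_j)^{-\xi_j}(cu_k)^{-\xi_k}$ by
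$$
D_c(\xi_j,\xi_k)=c^{-\xi_j-\xi_k}\sum_{\substack{1\le x,x'\le c\\ c\mid xx'}}\zeta(\xi_j,x/c)\,\zeta(\xi_k,x'/c).\tag{5.3}
$$
We have $\mathrm{Re}\,\xi_j>1$ exactly when $j<l$. By (5.1) in each of the two variables, and by the symmetry of $U$, the result is the sum of $U(m;c)\hat F_c(m)$ over the following set:
$$
\begin{aligned}
&m_3=0&&(l=3),\\
&m_2=0,\ m_3\ne0&&(l=2),\\
&m_1=0,\ m_2m_3\ne0&&(l=1).
\end{aligned}
$$
These three sets partition $\{m_1m_2m_3=0\}$.

We next sum over $c$ with the weight $b(c)$, applying Mellin inversion to $V_4$ and $V_5$. The function (5.3) is the continuation of $\sum_{c\mid qq'}q^{-\xi_j}q'^{-\xi_k}$. Comparison with (1.1) gives, in the region of absolute convergence,
$$
\sum_{n_4,n_5}n_4^{-z_4}n_5^{-z_5}(n_4n_5)^{z_l}D_{n_4n_5}(\xi_j,\xi_k)=Z_{\{j,k\}}(z).
$$
Since $D_c$ grows polynomially in $c$, this identity persists for our $z_1,z_2,z_3$ when $\mathrm{Re}\,z_4$ and $\mathrm{Re}\,z_5$ are large. We then move these two variables to $\mathrm{Re}\,z_\nu=\nu\eta$, crossing no pole. Let $\mathcal H_J$ be the contribution of the term $J$ of (1.4) to (2.3), on the contours $\mathrm{Re}\,z_\nu=\nu\eta$. We have shown that
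$$
\mathcal I_0=\mathcal H_{\{1,2\}}+\mathcal H_{\{1,3\}}+\mathcal H_{\{2,3\}}.\tag{5.4}
$$

Each of the seven other sets $J$ contains $4$ or $5$. In $\mathcal H_J$ we translate $z_4$ and $z_5$ together to the right by $u=\frac12-5\eta$. By (1.2) no singularity is met. The product of the $\tilde V_\nu$ gains the factor $C^u$, and $y^{-z_J}\ll T^{-u}$. Hence, for $\eta$ small enough, (2.5) gives
$$
\mathcal H_J\ll T^{1+O(\eta)}(C/T)^u\ll T^{9/10+\varepsilon}.
$$
This proves

**Lemma 3.** *We have $\mathcal I_0=\mathcal H+O(T^{9/10+\varepsilon})$.*

&nbsp;

**6.** We turn to $\mathcal I_1$, which we shall express by sums of Kloosterman sums. Since $u_j^\ell\,\partial_{u_j}^\ell F_c\ll K^\ell$, partial integration allows us to assume that
$$
1\le|m_j|\le M_j:=T^{\varepsilon-1}KCN_j .
$$
We have $CN_3=X$ and $C^2N_1N_2\asymp T^2C/N_3\le T^2N_5$. Together with (2.5) and $K\le T^{1/5}$, these give
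$$
M_3\ll T^\varepsilon R,\qquad M_1M_2\ll T^\varepsilon K^2R,\qquad \frac{\sqrt{M_1M_2M_3}}{C}\ll T^\varepsilon\Big(\frac{K^3}T\Big)^{1/2}\ll T^{-1/5+\varepsilon}.\tag{6.1}
$$

To separate the variables, we apply Mellin inversion in (4.1): to $w$ on the line $\frac12+i\tau$, and to $V_j$ on the line $iv_j$. We insert the factor $e^{-2\pi\rho(u_1+u_2+u_3)}$ with $\rho>0$, and use
$$
\int_0^\infty u^{-\frac12-i\lambda}e^{-2\pi(\rho-im)u}du=\Gamma\left(\tfrac12-i\lambda\right)\big(2\pi(\rho-im)\big)^{-\frac12+i\lambda}.
$$
For real $\lambda$ the right side is at most $|m|^{-1/2}$ in absolute value. So we may let $\rho\to0$, and we obtain
$$
c\hat F_c(m)=\int_{\mathbb R^3}\prod_{j=1}^3\Big\{\tilde V_j(iv_j)\,c^{-iv_j}|m_j|^{-\frac12+i(v_k+v_l)}\Big\}\,\Psi\Big(\frac{4\pi\sqrt{|m_1m_2m_3|}}c\Big)dv,\tag{6.2}
$$
with $\{j,k,l\}=\{1,2,3\}$. Here
$$
\Psi(x)=\int\Omega(\tau)x^{2i\tau}d\tau,\qquad |\Omega(\tau)|\le\left|\tilde w\left(\tfrac12+i\tau\right)\right|\ll\frac{T^{1/2}}K\Big(1+\frac{|\tau|}K\Big)^{-B}.\tag{6.3}
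$$
The function $\Omega$ depends on $v_1,v_2,v_3$ and on the signs of the $m_j$, but not otherwise on $m$ or $c$.

The sum $U$ reduces to Kloosterman sums by a well-known identity, which we verify. By symmetry,
$$
U(m;c)=\sum_{xx'\equiv m_1\ (c)}e\Big(\frac{m_2x+m_3x'}c\Big).
$$
Classify $x'$ according to $\delta=(x',c)$. The congruence requires $\delta\mid m_1$, and it then determines $x$ modulo $c/\delta$. The sum over $x$ vanishes unless $\delta\mid m_2$. Thus
$$
U(m;c)=\sum_{\delta\mid(m_1,m_2,c)}\delta\,S(m_3,m_1m_2/\delta^2;c/\delta).\tag{6.4}
$$

Recall that $c=n_4n_5$, and put $\delta_5=(\delta,n_5)$, $\delta_4=\delta/\delta_5$. The triples $(n_4,n_5,\delta)$ with $\delta\mid n_4n_5$ are then parametrised by
$$
n_5=\delta_5r,\qquad (r,\delta_4)=1,\qquad n_4=\delta_4c'/r,\qquad c'\equiv0\bmod r,
$$
where $c'=c/\delta$ and $r\ll R$. We write $m=|m_3|$ and $n=|m_1m_2|/\delta^2$. We fix $\delta_4,\delta_5$ and the signs, and divide into ranges $M<m\le2M$, $M'<n\le2M'$. The argument of $\Psi$ is now
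$$
x=\frac{4\pi\sqrt{mn}}{c'}\in[x_0/4,\,8x_0],\qquad x_0=\frac{4\pi\delta\sqrt{MM'}}C .
$$

We insert the redundant factor $\psi(x/x_0)$, where $\psi$ is a fixed smooth function supported in $[\frac18,16]$ and equal to $1$ on $[\frac14,8]$. After that we apply Mellin inversion to $V_4(\delta_4c'/r)$ on the line $iv_4$. We may restrict to $|v_j|\le T^\varepsilon$, $1\le j\le4$, with a negligible error. The remaining power of $c'$ is
$$
c'^{-iv}=x^{iv}(4\pi\sqrt{mn})^{-iv},\qquad v=v_1+\dots+v_4 .
$$

In (6.2) we have $|m_1m_2|^{-1/2}=\delta^{-1}n^{-1/2}$, and the sum of $1/(\delta_4\delta_5)$ over $\delta_4\delta_5\le4C$ is $O(\log^2T)$. Hence $\mathcal I_1$ is bounded, apart from a negligible term, by $T^\varepsilon$ times the supremum of expressions
$$
E=\sum_{r\ll R}\Big|\sum_{m,n}\alpha_m\beta_n\sum_{c\equiv0\ (r)}\frac{S(m,\pm n;c)}c\,\phi\Big(\frac{4\pi\sqrt{mn}}c\Big)\Big|,\qquad \phi(x)=x^{iv}\psi(x/x_0)\Psi(x).\tag{6.5}
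$$
Here $\alpha_m=m^{-1/2+i\lambda}$ on a subinterval of $(M,2M]$ and vanishes elsewhere, with real $\lambda\ll T^\varepsilon$. The sequence $\beta_n\ll n^{-1/2+\varepsilon}$ is supported in $(M',2M']$. None of $\alpha,\beta,\phi$ depends on $r$. By (2.5) and (6.1),
$$
M\ll T^\varepsilon R,\qquad M'\ll T^\varepsilon K^2R,\qquad \frac{\sqrt{MM'}}{R^2}\ll x_0\ll T^{-1/5+\varepsilon}.\tag{6.6}
$$

&nbsp;

**7.** The Kuznetsov formula for $\Gamma_0(r)$ [3, Theorem 1] reads
$$
\sum_{c\equiv0\ (r)}\frac{S(m,\pm n;c)}c\,\phi\Big(\frac{4\pi\sqrt{mn}}c\Big)=\int_{(r)}\overline{\rho_f(m)}\rho_f(\pm n)\,\hat\phi_\pm(\kappa_f)\,df .\tag{7.1}
$$
Here $f$ runs over three families:

- an orthonormal basis of even or odd Maass cusp forms, with eigenvalues $\frac14+\kappa_f^2$;
- the Eisenstein series of all cusps, at the points $\frac12+i\kappa_f$;
- for the plus sign only, orthonormal bases of holomorphic cusp forms of even weights $\kappa_f$.

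The $\rho_f(n)$ are the Fourier coefficients at infinity, including the normalising factors of [3, Theorem 2]. On each family, $df$ is an absolute constant times counting measure or Lebesgue measure. For holomorphic forms of weight $k$ the transform is $i^k\int J_{k-1}(x)\phi(x)\,dx/x$. For the other two families it is, in the normalisation of [16, (11.6)],
$$
\begin{aligned}
\hat\phi_+(\kappa)&=\frac{\pi i}{2\sinh\pi\kappa}\int_0^\infty\big(J_{2i\kappa}(x)-J_{-2i\kappa}(x)\big)\phi(x)\frac{dx}x,\\
\hat\phi_-(\kappa)&=2\cosh\pi\kappa\int_0^\infty K_{2i\kappa}(x)\phi(x)\frac{dx}x .
\end{aligned}\tag{7.2}
$$

We use three inequalities of Deshouillers and Iwaniec [3, Theorems 2, 6 and 7]. Let $\gamma_n$ be supported in $(N,2N]$, put $\gamma(f)=\sum_n\gamma_n\rho_f(n)$, and let $L,Q,\Lambda\ge1$. Then
$$
\int_{(r),\ |\kappa_f|\le L}|\gamma(f)|^2df\ll\Big(L^2+\frac{N^{1+\varepsilon}}r\Big)\|\gamma\|_2^2,\tag{7.3}
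$$
$$
\sum_{r\le Q}\ \sum_{f\ \text{exceptional}}\Lambda^{2|\kappa_f|}|\gamma(f)|^2\ll(QN)^\varepsilon\big(Q+N+N\sqrt\Lambda\big)\|\gamma\|_2^2 .\tag{7.4}
$$
If $\gamma$ is the characteristic function of an interval, the left side of (7.4) is
$$
\ll(QN)^\varepsilon\big(Q+N+\sqrt{N\Lambda}\big)N .\tag{7.5}
$$
The same bounds hold with $\rho_f(-n)$ in the non-holomorphic families, because reflection in the imaginary axis normalises $\Gamma_0(r)$.

We now estimate the transforms of the function $\phi$ in (6.5). We have
$$
\tilde\phi(\xi)=\int\Omega(\tau)\,x_0^{\xi+iv+2i\tau}\,\tilde\psi(\xi+iv+2i\tau)\,d\tau .
$$
By (6.3), it follows that uniformly for $\mathrm{Re}\,\xi\ge-1$,
$$
\tilde\phi(\xi)\ll\frac{T^{1/2+\varepsilon}}K(16x_0)^{\mathrm{Re}\,\xi}\Big(1+\frac{|\mathrm{Im}\,\xi|}K\Big)^{-3}.\tag{7.6}
$$
Inserting the power series of the Bessel functions in (7.2), we get
$$
\hat\phi_\pm(\kappa)=\frac{\pi i\,\big(p_\pm(\kappa)-p_\pm(-\kappa)\big)}{2\sinh\pi\kappa},\qquad
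p_\pm(\kappa)=\sum_{\ell\ge0}\frac{(\mp1)^\ell\,2^{-2\ell-2i\kappa}\,\tilde\phi(2\ell+2i\kappa)}{\ell!\,\Gamma(\ell+1+2i\kappa)} .
$$
We have $16x_0<1$, and $|\Gamma(\ell+1+2i\kappa)|\gg|\Gamma(1+2i\kappa)|$ for $|\mathrm{Im}\,\kappa|\le\frac14$. Therefore (7.6) and Stirling's formula give, for real or exceptional $\kappa$,
$$
\hat\phi_\pm(\kappa)\ll\frac{T^{1/2+\varepsilon}}K\,x_0^{-2|\mathrm{Im}\,\kappa|}\,(1+|\kappa|)^{-1/2}\Big(1+\frac{|\kappa|}K\Big)^{-3}.\tag{7.7}
$$
For $|\kappa|\le1/\log T$ we have used the maximum principle on the circle $|\kappa|=1/\log T$, together with $x_0\gg1/T$. In the holomorphic case the power series gives the bound $T^{1/2+\varepsilon}K^{-1}/(k-1)!$, so (7.7) holds there too.

&nbsp;

**8.** We insert (7.1) into (6.5), and note that $\|\alpha\|_2,\|\beta\|_2\ll T^\varepsilon$.

Consider first the non-exceptional $f$ with $1+|\kappa_f|\asymp L$. By Cauchy's inequality in $r$ and $f$, and by (7.3) and (7.7), their contribution is
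$$
\ll\frac{T^{1/2+\varepsilon}}{KL^{1/2}}\Big(1+\frac LK\Big)^{-3}(L^2R+M)^{1/2}(L^2R+M')^{1/2}.
$$
By (6.6), this is $\ll T^{1/2+\varepsilon}RL^{1/2}(1+L/K)^{-2}$. Summation over dyadic $L$ gives
$$
O\big(T^{1/2+\varepsilon}RK^{1/2}\big).\tag{8.1}
$$

For the exceptional forms we put $\Lambda_1=R^2/M$ and $\Lambda_2=1+R/M'$. By (6.6),
$$
x_0^{-1}\ll(R\Lambda_1\Lambda_2)^{1/2},\qquad\text{so that}\qquad x_0^{-2|\kappa_f|}\ll R^\theta(\Lambda_1\Lambda_2)^{|\kappa_f|}.
$$
Partial summation and (7.5) give
$$
\sum_{r\ll R}\ \sum_{f\ \text{exceptional}}\Lambda_1^{2|\kappa_f|}\Big|\sum_m\overline{\alpha_m}\rho_f(m)\Big|^2\ll T^\varepsilon\big(R+M+\sqrt{M\Lambda_1}\big)\ll T^\varepsilon R .
$$
By (7.4), the corresponding sum with $\Lambda_2$ and $\beta$ is $\ll T^\varepsilon(R+M')\ll T^\varepsilon K^2R$. Cauchy's inequality and (7.7) now bound the exceptional contribution by
$$
T^{1/2+\varepsilon}K^{-1}R^\theta\cdot R^{1/2}\cdot KR^{1/2}=T^{1/2+\varepsilon}R^{1+\theta}.\tag{8.2}
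$$
Since $R=T^{2/5}$, we have proved

**Lemma 4.** *We have $\mathcal I_1\ll T^{9/10+\varepsilon}\big(K^{1/2}+T^{2\theta/5}\big)$.*

Lemmas 2–4 and (2.4) now give

**Theorem 1.** *Let $g$ be admissible with parameter $K$, and let $|a_\nu|\le1/\log T$. Then*
$$
\int g(t)\chi(s)^{-2}\prod_{\nu=1}^5\zeta(s+a_\nu)\,dt=\int g(t)\,\Phi\Big(\frac t{2\pi};a\Big)dt+O\Big(T^{9/10+\varepsilon}\big(K^{1/2}+T^{2\theta/5}\big)\Big).\tag{8.3}
$$
*In particular, for bounded $K$ the error is $O(T^{151/160+\varepsilon})$, and it is $O(T^{9/10+\varepsilon})$ on Selberg's eigenvalue conjecture.*

REMARK 3. By the functional equation, the product multiplying $g(t)$ on the left equals
$$
y^{-a_4-a_5}\,\zeta(s+a_1)\zeta(s+a_2)\zeta(s+a_3)\,\zeta(1-s-a_4)\zeta(1-s-a_5)\,\big(1+O(1/T)\big).
$$
The ten terms of $\Phi$ are those of the recipe in [2]: one diagonal term, six with one pair of shifts exchanged, and three with two pairs exchanged.

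&nbsp;

**9.** For the Gram points we need all the integrals
$$
M_k(g)=\int g(t)\zeta(s)^5\chi(s)^{-k}dt,\qquad k\in\mathbb Z .
$$
Since $\overline{\zeta(s)}=\chi(s)^{-1}\zeta(s)$, we have $M_{5-k}(g)=\overline{M_k(g)}$. The case $k=2$ is Theorem 1 with $a=0$. The cases $k\le1$ are classical, and we recall the argument.

For $|k|>T$, repeated partial integration gives $M_k(g)\ll|k|^{-B}$. For $-T\le k\le1$, we replace $\zeta(s)^5$ by $\sum_nd_5(n)\omega(n/Y)n^{-s}$, with a negligible error. If $k\le0$, the phase $2k\vartheta(t)-t\log n$ has derivative bounded away from zero unless $k=0$ and $n=1$. So $M_k(g)$ is negligible for $k<0$, and $M_0(g)$ differs negligibly from $\int g$.

If $k=1$, only $n\asymp T$ matter. For these, stationary phase at $t=2\pi n$ gives
$$
\int g(t)\chi(s)^{-1}n^{-s}dt=w(n)+O(K^2/T).
$$
We evaluate $\sum_n d_5(n)w(n)$ by Mellin inversion, moving the contour to the critical line and using (6.3) and Weyl's bound. The result is
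$$
M_1(g)=\int g(t)Q_1(\log y)\,dt+O(T^{2/3+\varepsilon}),\qquad Q_1(x)=\mathop{\mathrm{Res}}_{z=0}\ \zeta(1+z)^5e^{xz}.\tag{9.1}
$$
We put $Q_0=1$ and $Q_{5-k}=Q_k$. Then, for $0\le k\le5$, the integral $M_k(g)$ equals $\int g(t)Q_k(\log y)\,dt$ with the error term of (8.3).

The Gram points are defined by $\vartheta(t_n)=n\pi$, $t_n>7$. Poisson's formula in the variable $\vartheta(t)/\pi$ gives
$$
\sum_ng(t_n)\,\zeta\left(\tfrac12+it_n\right)^5=\frac1\pi\sum_{k\in\mathbb Z}M_k(g\vartheta').
$$
The weight $g\vartheta'/\log T$ is admissible. Hence we have

**Lemma 5.** *With the error term of (8.3), the sum $\sum_ng(t_n)\zeta(\frac12+it_n)^5$ equals*
$$
\frac1\pi\int g(t)\,(\log y)\,(Q_0+Q_1+Q_2)(\log y)\,dt .
$$

&nbsp;

**10.** It remains to remove the weight. Let $G=T^{46/55}$. By a smooth dyadic partition towards each endpoint, the characteristic function of $[T,2T]$ is the sum of $O(\log T)$ admissible weights with $K\ll T/G=T^{9/55}$, and of a bounded function supported within $O(G)$ of the endpoints. The admissible weights contribute errors
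$$
\ll T^{9/10+9/110+\varepsilon}+T^{151/160+\varepsilon}\ll T^{54/55+\varepsilon}.
$$

For the remainder we use the bounds of Iwaniec [10] and Heath-Brown [6]:
$$
\int_T^{T+T^{2/3}}|\zeta(s)|^4dt\ll T^{2/3+\varepsilon},\qquad\int_0^T|\zeta(s)|^{12}dt\ll T^{2+\varepsilon}.
$$
On an interval $\Delta$ of length $O(G)$ at height $\asymp T$, Hölder's inequality gives
$$
\int_\Delta|\zeta(s)|^5dt\le\Big(\int_\Delta|\zeta(s)|^4dt\Big)^{7/8}\Big(\int_\Delta|\zeta(s)|^{12}dt\Big)^{1/8}\ll G^{7/8}T^{1/4+\varepsilon}=T^{54/55+\varepsilon}.
$$
The same bound holds for the sum of $|\zeta(\frac12+it_n)|^5$ over $t_n\in\Delta$. Indeed, a unit interval contains $O(\log T)$ Gram points, and by [8, Lemma 7.1],
$$
|\zeta(s)|^5\ll(\log T)\Big(1+\int_{|v|\le\log^2T}|\zeta(s+iv)|^5e^{-|v|}dv\Big).
$$
The main terms change by $O(GT^\varepsilon)$. Replacing $T$ by $T/2,T/4,\dots$ and adding, we arrive at

**Theorem 2.** *Let $Q_0=1$, let $Q_1$ be as in (9.1) and $Q_2$ as in Lemma 1, and put $Q_{5-k}=Q_k$. For $0\le k\le5$ we have, unconditionally,*
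$$
\int_0^T\zeta\left(\tfrac12+it\right)^{5-k}\zeta\left(\tfrac12-it\right)^kdt=\int_0^TQ_k\Big(\log\frac t{2\pi}\Big)dt+O\big(T^{54/55+\varepsilon}\big).
$$
*In particular,*
$$
\int_0^T\left|\zeta\left(\tfrac12+it\right)\right|^4\zeta\left(\tfrac12+it\right)dt\sim\frac1{144}\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big)\,T\log^6T .
$$
*At the Gram points,*
$$
\sum_{t_n\le T}\zeta\left(\tfrac12+it_n\right)^5=\frac1\pi\int_0^T\Big(\log\frac t{2\pi}\Big)(Q_0+Q_1+Q_2)\Big(\log\frac t{2\pi}\Big)dt+O\big(T^{54/55+\varepsilon}\big),
$$
*and this is asymptotic to $\mathfrak a\,T\log^7T/(144\pi)$, with $\mathfrak a$ as in (1.3).*

Every mixed moment of order five of the real and imaginary parts of $\zeta(\frac12+it)$ is a linear combination of the six integrals above, and is thus evaluated as well.

**Problems:**

(1) Can the factor $T^{2\theta/5}$ be removed from (8.3) unconditionally?

(2) Does an analogue of Theorem 1 hold for the mean of $L(\frac12,\psi)^3L(\frac12,\bar\psi)^2$ over the characters $\psi$ to a large prime modulus?

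(3) Can the mean of $|\zeta|^4\zeta^2=\chi^{-2}\zeta^6$ be evaluated?

In (2) no stationary phase fixes the product of the five lengths. In (3) the two shortest variables can have product $T^{2/3}$, whereas (8.1) is useful only for levels below $T^{1/2}$. Our argument does not reach either case.
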